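\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\HH}[2]{\operatorname{H}_{#1}(#2)}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{subsection}

\begin{document}

\title[Free actions with small relative homology]{The Halperin--Carlsson bound fails for\\ pairs, spectra, and local coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
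Conjectures of Halperin and Carlsson predict that a nonempty finite complex with a free action of a torus, or of an elementary abelian $p$-group, of rank $r$ has total Betti number at least $2^r$. We show that the relative and the stable forms of this bound are false for every $r\ge 8$ and in every characteristic other than two, and that they fail by a factor exponential in $r$. The bound also fails for homology twisted by a double cover and, when $r\ge 48$, it does so on closed manifolds. The examples are built from a pair with two free cells whose homology is that of a complex of Iyengar and Walker. The conjectures for spaces with constant coefficients are not settled here.
\end{abstract}

\maketitle

\section{Introduction}
\label{se:intro}

A space on which a torus acts freely is assembled from copies of that torus, and every copy brings a large amount of homology with it. Gluing makes some of these classes cancel. It has long been expected that, however cleverly one glues, what survives is no smaller than the homology of a single orbit.

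To be precise, write $b(X;k)$ for the total rank of the homology of a space $X$ with coefficients in a field $k$. Halperin~\cite[Problem~1.4]{Ha} conjectured that $b(X;\BQ)\ge 2^r$ when a torus of rank $r$ acts freely on a nonempty finite complex $X$. Carlsson~\cite{Ca} proposed the same bound for $(\BZ/p)^r$, with coefficients in characteristic $p$.

A standard approach to these conjectures is to replace $X$ by a complex of free modules and then forget the space. VandeBogert~\cite{Va} has recently carried this out for $p=2$, and so proved Carlsson's conjecture at that prime. In all other characteristics the algebraic statements are false: Iyengar and Walker~\cite{IW} found counterexamples for each $r\ge 8$. They noted that their rational examples do not come from free actions on spaces, and R\"uping and Stephan~\cite{RS} proved the same for the modular ones.

Between complexes of modules and spaces lie three intermediate settings: pairs of free complexes, finite free equivariant spectra, and spaces with local coefficients of rank one. Their homology need not be dual to a ring with unit. However, they are still topological objects, and in particular they have homology in all characteristics at once. Thus one may ask:

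\medskip

\emph{Does the bound $2^r$ hold for pairs, for spectra, or with local coefficients?}

\medskip

We answer this question. Write $r=16m+8e+j$ with $0\le e\le 1$ and $0\le j\le 7$, and set
\[
c(r):=50252^{m}\cdot 252^{e}\cdot 2^{j}\,.
\]
One has $c(r)<2^r$ for $r\ge 8$ and $2c(r)<2^r$ for $r\ge 48$. Moreover, $c(r)<1.3\cdot(1.968)^r$ for all $r$. Given a double cover of a space, $k_\ve$ denotes the local system of rank one on which a loop acts by $1$ if it lifts to the cover and by $-1$ otherwise.

\begin{theorem}
\label{th:main}
Let $r\ge 8$ and let $G$ be either the torus of rank $r$ or the group $(\BZ/p)^r$, for a prime $p$. There exist spaces as below for which the stated inequalities hold over every field $k$ with $\chr k\ne 2$.
\begin{enumerate}[\quad\rm(1)]
\item
A pair $(W,A)$ of finite free $G$-complexes with $0<b(W,A;k)\le c(r)$.
\item
A finite free $G$-spectrum $E$ with $0<b(E;k)\le c(r)$.
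\item
A connected finite free $G$-complex $X$, with an equivariant double cover, such that $0<b(X;k_\ve)\le c(r)$.
\item
A closed connected orientable manifold $M$, with a smooth free $G$-action and an equivariant double cover, such that $0<b(M;k_\ve)\le 2c(r)$.
\end{enumerate}
\end{theorem}

Combined with VandeBogert's theorem, this shows that the relative form of Carlsson's conjecture holds in every rank if and only if $p=2$; see Remark~\ref{re:two}. The theorem falls short of deciding the conjectures of Halperin and Carlsson themselves: with constant coefficients we have no example below $2^r$.

The mechanism behind the cancellation is due to Iyengar and Walker~\cite{IW}, who trace it to work of Allday and Halperin. One takes the mapping cone of multiplication by a symplectic form in an exterior algebra. That this multiplication has maximal rank, also in suitable positive characteristics, was proved by Conca, Herbig, and Iyengar~\cite{CHI}. For tori and $k=\BQ$, the failure of the bound for spectra can also be deduced from \cite{IW} and the algebraic model for free rational spectra of Greenlees and Shipley~\cite{GS}. That route gives no information modulo $p$. The contribution here is a direct realization of the mapping cone over the integers, which treats all odd primes at once, and the passage from there to local coefficients and manifolds.

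Conventions on free complexes are in Section~\ref{se:free}. The basic pair is constructed in Section~\ref{se:pairs}, where parts (1) and (2) are proved. Parts (3) and (4) are the subject of Section~\ref{se:twisted}. In Section~\ref{se:optimal} we show that the basic pair is as small as possible among pairs with cells in two dimensions. The linear algebra is in Appendix~\ref{se:lefschetz}, and Appendix~\ref{se:tables} has tables.

\section{Free complexes}
\label{se:free}

Throughout, $k$ is a field and $T:=(S^1)^r$. When $G$ is a compact Lie group, a \emph{finite free $G$-complex} is a $G$-CW complex with finitely many cells, each of the form $G\times D^m$; we call such a cell a free $m$-cell. A \emph{finite free $G$-pair} $(W,A)$ consists of a finite free $G$-complex $W$ and a $G$-subcomplex $A$. A \emph{finite free $G$-spectrum} is one built from finitely many cells $G_+\wedge S^m$. Its homology is that of the underlying spectrum.

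For a local system $L$ of $k$-vector spaces on $W$ set
\[
b(W,A;L):=\sum_{i}\rank_k\HH i{W,A;L}\,.
\]
We use without further comment the basic results of algebraic topology found in \cite{Hat}.

\subsection{The Pontryagin ring}
\label{ss:pontryagin}
Multiplication in $T$ makes $\Lambda:=\HH *{T;k}$ into an exterior algebra on $r$ generators of degree one, namely the classes of the coordinate circles. The same holds with coefficients in $\BZ$. For any $T$-pair $(V,A)$ the action of $T$ and the cross product give $\HH *{V,A;k}$ the structure of a graded $\Lambda$-module.

Given a map $\psi\colon S^{m-1}\to V$, let $W$ be obtained from $V$ by attaching $T\times D^m$ along
\[
T\times S^{m-1}\lra V\,,\qquad (t,x)\mapsto t\cdot\psi(x)\,.
\]
By excision and the K\"unneth formula, $\HH *{W,V;k}$ is a free $\Lambda$-module on the class $u$ of the disc $\{1\}\times D^m$. Write $[\psi]$ for the image of the fundamental class of $S^{m-1}$ in $\HH{m-1}{V,A;k}$. By naturality of the cross product, the connecting map of the triple $(W,V,A)$ is given by
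\begin{equation}
\label{eq:boundary}
\partial(\lambda u)=(-1)^{|\lambda|}\lambda\,[\psi]\qquad\text{for homogeneous $\lambda\in\Lambda$.}
\end{equation}

\subsection{Products}
\label{ss:products}
If $(W,A)$ is a finite free $T$-pair and $(W',A')$ is a finite free $T'$-pair, then
\[
(W,A)\times(W',A'):=(W\times W',\ A\times W'\cup W\times A')
\]
is a finite free $(T\times T')$-pair. By the K\"unneth formula its total Betti number is
\[
b(W,A;k)\cdot b(W',A';k)\,.
\]

\subsection{Finite subgroups}
\label{ss:restriction}
Let $G\cong(\BZ/p)^r$ be the subgroup of elements of order dividing $p$ in $T$. Subdividing each circle into $p$ arcs makes $T$ a finite free $G$-complex. Induction on the cells and equivariant cellular approximation show that every finite free $T$-pair is $G$-homotopy equivalent to a finite free $G$-pair. Likewise, a finite free $T$-spectrum restricts to a finite free $G$-spectrum. These operations do not change homology, so it suffices to prove Theorem~\ref{th:main} for $T$.

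\section{Pairs and spectra}
\label{se:pairs}

In this section we construct the basic example. Fix an integer $n\ge 1$ and let $T$ have rank $2n$. Let $x_1,y_1,\dots,x_n,y_n$ be the classes of the coordinate circles and set
\[
w:=\sum_{i=1}^n x_iy_i\quad\text{in $\HH 2{T;\BZ}$.}
\]
No nonzero multiple of $w$ is carried by a sphere, for $T$ is aspherical. The point is that this changes after suspension.

\subsection{The first cell}
\label{ss:first}
Let $A:=(S^5)^{2n}$, with the $i$th circle acting on the $i$th sphere by complex multiplication. This is a $4$-connected finite free $T$-complex. Choose a point $a$ in its zero-skeleton and set
\[
V:=A\cup(T\times D^2)\,,
\]
where the cell is attached by the map $(t,x)\mapsto t\cdot a$. There is a $T$-equivariant homeomorphism $V/A\cong T_+\wedge S^2$. Let $v$ in $\HH 2{V,A;\BZ}$ be the class of $\{1\}\times D^2$.

\begin{lemma}
\label{le:spherical}
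There is a map $\psi\colon S^4\to V$ with $[\psi]=wv$ in $\HH 4{V,A;\BZ}$.
\end{lemma}

\begin{proof}
We first find a sphere in $V/A$. Let $T_i\subseteq T$ be the coordinate torus of rank two with fundamental class $x_iy_i$. The top cell of $T_i$ is attached by a commutator, which becomes null-homotopic on suspension, so $\Sigma T_i\simeq S^2\vee S^2\vee S^3$. Therefore
\[
(T_i)_+\wedge S^2\simeq S^2\vee\Sigma^2T_i\simeq S^2\vee S^3\vee S^3\vee S^4\,.
\]
The Hurewicz map of this space is onto in degree four. Hence $x_iy_iv$ is in the image of the Hurewicz map
\[
\pi_4(V/A)\lra \HH 4{V/A;\BZ}\cong\HH 4{V,A;\BZ}\,.
\]
That map is additive, so $wv$ is in its image as well.

It remains to check that the quotient map $q\colon V\to V/A$ is onto on $\pi_4$. Both spaces are simply connected: the pair $(T\times D^2,T\times S^1)$ has ordinary cells only in dimensions two and higher, and $A$ is simply connected. The reduced homology of $A$ vanishes in degrees up to four. Thus $\HH i{q;\BZ}$ is bijective for $i\le 4$ and surjective for $i=5$. By the relative Hurewicz theorem $q$ is $5$-connected, and this completes the proof.
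\end{proof}

\subsection{The second cell}
\label{ss:second}
Let $\psi$ be as in Lemma~\ref{le:spherical}. After a homotopy its image lies in the equivariant $4$-skeleton of $V$. Attach a free $5$-cell along $\psi$, as in \ref{ss:pontryagin}, and set
\[
W_n:=V\cup(T\times D^5)\quad\text{and}\quad A_n:=A\,.
\]
This is a finite free $T$-pair with $W_n$ connected. It has two relative cells, and its construction does not involve $k$.

\begin{theorem}
\label{th:pair}
For each integer $n\ge 1$ and each field $k$ one has
\[
b(W_n,A_n;k)=
\begin{cases}
\binom{2n+2}{n+1} & \text{if $\chr k=0$ or $\chr k>(n+1)/2$,}\\[2pt]
\frac13(2\cdot4^n+3^{n+1}+1) & \text{if $\chr k=3$,}\\[2pt]
4^n+2^n & \text{if $\chr k=2$.}
\end{cases}
\]
\end{theorem}

\begin{proof}
Let $u$ be the class of the $5$-cell. The exact sequence of the triple $(W_n,V,A_n)$ reads
\[
\cdots\lra \Lambda u\xrightarrow{\ \partial\ }\Lambda v\lra \HH *{W_n,A_n;k}\lra\Lambda u\xrightarrow{\ \partial\ }\Lambda v\lra\cdots
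\]
By \eqref{eq:boundary} and the choice of $\psi$ one has $\partial(\lambda u)=(-1)^{|\lambda|}\lambda wv$. The sign affects neither the kernel nor the image. Writing $w$ also for the map $\Lambda\to\Lambda$ given by multiplication by $w$, one gets exact sequences
\begin{equation}
\label{eq:homology}
0\lra(\Coker w)_{i-2}\lra\HH i{W_n,A_n;k}\lra(\Ker w)_{i-5}\lra0\,.
\end{equation}
The kernel and the cokernel of an endomorphism of $\Lambda$ have the same rank. Thus
\[
b(W_n,A_n;k)=2\rank_k\Coker w\,,
\]
and the right hand side is computed in Proposition~\ref{pr:blocks}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, parts {\rm(1)} and {\rm(2)}]
By \ref{ss:restriction} we may assume that $G$ is the torus of rank $r=16m+8e+j$. When $\chr k\ne2$, Theorem~\ref{th:pair} yields
\[
b(W_4,A_4;k)=252\quad\text{and}\quad
b(W_8,A_8;k)=\begin{cases}50252&\text{if $\chr k=3$,}\\48620&\text{otherwise.}\end{cases}
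\]
Let $(W,A)$ be the product of $m$ copies of $(W_8,A_8)$, of $e$ copies of $(W_4,A_4)$, and of $j$ copies of $(S^1,\varnothing)$. By \ref{ss:products} this is a finite free $G$-pair with
\[
0<b(W,A;k)\le c(r)\,.
\]
This proves (1). Observe that $W$ is connected, and that $A$ is nonempty as $r\ge 8$.

The based $G$-complex $W/A$ is obtained from its base point by attaching finitely many free cells. Its suspension spectrum $E$ is thus a finite free $G$-spectrum, and the homology of $E$ is $\HH *{W,A;k}$. This proves (2).
\end{proof}

\begin{remark}
\label{re:two}
VandeBogert~\cite{Va} proves the following: if $\chr k=2$ and $G=(\BZ/2)^r$, then a bounded complex of finitely generated projective $kG$-modules with nonzero homology has homology of total rank at least $2^r$. This applies to the relative cellular chains of any finite free $G$-pair. Hence, for a prime $p$, the implication
\[
b(W,A;\BZ/p)\ne0\quad\Longrightarrow\quad b(W,A;\BZ/p)\ge2^r
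\]
holds for all $r$ and all finite free $(\BZ/p)^r$-pairs if and only if $p=2$. Given \ref{ss:restriction}, the corresponding statement for tori and a field $k$ holds if and only if $\chr k=2$.
\end{remark}

\section{Local coefficients and manifolds}
\label{se:twisted}

In this section we trade the subcomplex $A$ for a twist in the coefficients. Throughout $\chr k\ne2$.

The connected double cover of $S^1$ defines a local system $k_\ve$ on the circle. The cellular chain complex with these coefficients is $k\xrightarrow{\,-2\,}k$, and hence
\[
\HH *{S^1;k_\ve}=0\,.
\]
If $X$ is a $T$-space and $X\to S^1$ is constant on orbits, then pulling back gives a double cover of $X$ to which the action lifts. The local system of this cover is the pullback of $k_\ve$.

\begin{proposition}
\label{pr:twist}
Let $(W,A)$ be a finite free $T$-pair with $W$ connected. Let $T$ act on $W\times S^1$ through the first factor, and set
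\[
X:=(W\times\{1\})\cup(A\times S^1)\,,
\]
with the double cover induced by the projection to $S^1$. Then $X$ is a connected finite free $T$-complex and
\[
\HH *{X;k_\ve}\cong\HH *{W,A;k}\,.
\]
\end{proposition}

\begin{proof}
The space $X$ is a subcomplex of the finite free $T$-complex $W\times S^1$, and each of its points can be joined to $W\times\{1\}$ by a path. The K\"unneth formula gives
\[
\HH *{A\times S^1;k_\ve}\cong\HH *{A;k}\otimes_k\HH *{S^1;k_\ve}=0\,.
\]
This justifies the first isomorphism below. The second one is excision:
\[
\HH *{X;k_\ve}\cong\HH *{X,A\times S^1;k_\ve}\cong\HH *{W\times\{1\},A\times\{1\};k_\ve}\,.
\]
The projection to $S^1$ is constant on $W\times\{1\}$, so $k_\ve$ is trivial there.
\end{proof}

Passing to a closed manifold costs a factor of two. The argument is the familiar one with the boundary of a thickening.

\begin{proposition}
\label{pr:manifold}
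Let $X$ be a connected finite free $T$-complex with a map to $S^1$ that is constant on orbits. There is a closed connected orientable manifold $M$ with a smooth free $T$-action, and an equivariant map $M\to X$, such that
\[
b(M;k_\ve)=2\,b(X;k_\ve)\,.
\]
The manifold $M$ does not depend on $k$.
\end{proposition}

\begin{proof}
Let $d$ be the dimension of $X$ as a space. The orbit map $X\to X/T$ is a principal $T$-bundle over a finite complex. Choose a finite simplicial complex homotopy equivalent to $X/T$ and embed it in $\BR^s$, with $s$ so large that $s+r\ge2d+2$. Let $N$ be a compact smooth regular neighborhood of it. Pull the bundle back along a homotopy equivalence $N\to X/T$, and give the result the structure of a smooth principal bundle $P\to N$. The induced equivariant map $P\to X$ is a homotopy equivalence.

The compact manifold $P$ has dimension $s+r$. It is parallelizable, because both $N$ and the tangent bundle along the fibres are. The torus acts smoothly and freely on the closed orientable manifold $M:=\partial P$.

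Let $L$ be $k$ or $k_\ve$. Each of these is isomorphic to its dual. Thus Poincar\'e--Lefschetz duality gives
\[
\HH i{P,M;L}\cong\operatorname{H}^{s+r-i}(P;L)\cong\HH{s+r-i}{X;L}^*\,.
\]
These groups are zero for $i\le d+1$, whereas $\HH i{P;L}$ is zero for $i>d$. Hence all the maps $\HH i{P;L}\to\HH i{P,M;L}$ vanish, and there are exact sequences
\[
0\lra\HH{i+1}{P,M;L}\lra\HH i{M;L}\lra\HH i{P;L}\lra0\,.
\]
For $L=k$ and $i=0$ this shows that $M$ is connected. For $L=k_\ve$, summing over $i$ gives the stated equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, parts {\rm(3)} and {\rm(4)}]
Apply Proposition~\ref{pr:twist} to the pair constructed for part (1), and then apply Proposition~\ref{pr:manifold} to the result. For $G=(\BZ/p)^r$ restrict the actions as in \ref{ss:restriction}.
\end{proof}

\begin{remark}
\label{re:constant}
Parts of Theorem~\ref{th:main} can be phrased with absolute homology and constant coefficients. The complex $Y:=W/A$ has one fixed point, the action is free elsewhere, and
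\[
0<b(Y;k)-b(Y^G;k)\le c(r)\,.
\]
If $\widetilde M\to M$ is the double cover in part (4), then the homology of $\widetilde M$ splits into the two eigenspaces of the deck transformation, and so
\[
0<b(\widetilde M;k)-b(M;k)\le2c(r)\,.
\]
\end{remark}

\section{Pairs with cells in two dimensions}
\label{se:optimal}

The result below shows that the pairs in Theorem~\ref{th:pair} cannot be improved by adding cells, unless these occupy at least three dimensions.

\begin{proposition}
\label{pr:optimal}
Let $T$ have rank $r\ge 1$ and let $(W,A)$ be a finite free $T$-pair whose relative cells lie in at most two dimensions. For any field $k$ with $b(W,A;k)\ne0$ one has
\[
b(W,A;k)\ge\min\left\{2^r,\ 2\binom{r+1}{\lfloor(r+1)/2\rfloor}\right\}.
\]
\end{proposition}

\begin{proof}
Set $t:=\lfloor(r+1)/2\rfloor$. By \ref{ss:pontryagin}, the number $b(W,A;k)$ is the sum of the ranks of the kernel and of the cokernel of a map $\varphi\colon\Lambda^{a}\to\Lambda^{a'}$, given by a matrix whose entries all have the same degree $d\ge0$. Here $a$ and $a'$ count the cells in the two dimensions.

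If $d=0$, then the kernel and the cokernel are free over $\Lambda$, so $b(W,A;k)$ is a nonzero multiple of $2^r$. If $a\ne a'$, then their ranks differ by at least $2^r$. We may thus assume $d\ge1$ and $a=a'\ge1$, in which case
\[
b(W,A;k)=2\rank_k\Coker\varphi\,.
\]
When $a=d=1$ one has $\varphi^2=0$, so $\rank_k\Coker\varphi\ge2^{r-1}$.

In the remaining cases, compare the part of the target in degrees up to $t$ with the part of the source in degrees up to $t-d$. This gives
\[
\rank_k\Coker\varphi\ge a\sum_{i=t-d+1}^{t}\binom ri\,.
\]
If $d\ge2$, the right hand side is at least $\binom rt+\binom r{t-1}=\binom{r+1}t$. If $d=1$ and $a\ge2$, it is at least $2\binom rt$. This too is at least $\binom{r+1}t$, since $\binom rt\ge\binom r{t-1}$.
\end{proof}

For $r\le7$ the minimum in Proposition~\ref{pr:optimal} is $2^r$, so eight is the least rank in which a pair of this kind can violate the bound. For $r=2n\ge8$ the minimum is $\binom{2n+2}{n+1}$. It is attained by $(W_n,A_n)$ when $\chr k=0$ or $\chr k>(n+1)/2$.

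\appendix

\section{Jordan blocks of the symplectic form}
\label{se:lefschetz}

Here we compute the numbers used in the proof of Theorem~\ref{th:pair}. Let $\Lambda$ be the exterior algebra over $k$ on $x_1,y_1,\dots,x_n,y_n$, and let $w\colon\Lambda\to\Lambda$ be multiplication by $\sum_ix_iy_i$. The first case below is contained in \cite[Proposition~2.1]{IW}.

\begin{proposition}
\label{pr:blocks}
One has
\[
\rank_k\Coker w=
\begin{cases}
\binom{2n+1}{n} & \text{if $\chr k=0$ or $\chr k>(n+1)/2$,}\\[2pt]
\frac16(2\cdot4^n+3^{n+1}+1) & \text{if $\chr k=3$,}\\[2pt]
\frac12(4^n+2^n) & \text{if $\chr k=2$.}
\end{cases}
\]
\end{proposition}

\begin{proof}
In the first case, \cite[Proposition~A.2]{CHI} states that $w\colon\Lambda_i\to\Lambda_{i+2}$ is one-to-one when $i\le n-1$ and onto when $i\ge n-1$. Hence
\[
\rank_k\Coker w=\sum_{i=0}^n\left[\binom{2n}i-\binom{2n}{i-2}\right]=\binom{2n}n+\binom{2n}{n-1}=\binom{2n+1}n\,.
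\]

For the other cases, note that $w$ is nilpotent, so the rank of its cokernel is the number of its Jordan blocks. Set $J_s:=k[z]/(z^s)$, and let $z$ act on a tensor product of $k[z]$-modules as $z\otimes1+1\otimes z$. The exterior algebra on $x_i,y_i$, with $z$ acting as $x_iy_i$, is $J_1\oplus J_1\oplus J_2$. As the elements $x_iy_i$ are central in $\Lambda$, there is an isomorphism of $k[z]$-modules
\[
\Lambda\cong(J_1\oplus J_1\oplus J_2)^{\otimes n}\,,
\]
where $z$ acts on $\Lambda$ as $w$. Let $\alpha_n$ and $\beta_n$ be the numbers of blocks of size one and of size two, so that $\alpha_0=1$ and $\beta_0=0$.

Suppose $\chr k=3$. In $k[z_1,z_2]/(z_1^2,z_2^2)$ the element $z=z_1+z_2$ has $z^2=2z_1z_2\ne0$ and $z^3=0$. In $k[z_1,z_2]$ one has $(z_1^2,z_2^3)=(z_1^2,z^3)$. These observations give
\[
J_2\otimes J_2\cong J_1\oplus J_3\quad\text{and}\quad J_2\otimes J_3\cong J_3\oplus J_3\,.
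\]
Thus all blocks have size at most three, and
\[
\alpha_{n+1}=2\alpha_n+\beta_n\quad\text{and}\quad\beta_{n+1}=\alpha_n+2\beta_n\,.
\]
It follows that $\alpha_n=(3^n+1)/2$ and $\beta_n=(3^n-1)/2$. Since $\Lambda$ has rank $4^n$, the number of blocks is $(4^n+2\alpha_n+\beta_n)/3$, as claimed.

Suppose $\chr k=2$. Then $(z_1^2,z_2^2)=(z_1^2,z^2)$, and so $J_2\otimes J_2\cong J_2\oplus J_2$. All blocks have size at most two and $\alpha_n=2^n$. The number of blocks is $(4^n+\alpha_n)/2$.
\end{proof}

\section{Tables and questions}
\label{se:tables}

For the smallest counterexample, $(W_4,A_4)$, the exact sequences \eqref{eq:homology} give the following Betti numbers in every characteristic other than two.
\[
\begin{array}{c|cccccccccccc}
i&2&3&4&5&6&7&8&9&10&11&12&13\\\hline
\rank_k\operatorname{H}_i&1&8&27&48&42&0&0&42&48&27&8&1
\end{array}
\]
Here are the values of $b(W_n,A_n;k)$ from Theorem~\ref{th:pair}, next to the total Betti number $4^n$ of one orbit.
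\[
\begin{array}{c|rrrrrr}
n&3&4&5&6&7&8\\\hline
4^n&64&256&1024&4096&16384&65536\\\hline
\chr k=0&70&252&924&3432&12870&48620\\
\chr k=3&70&252&926&3460&13110&50252\\
\chr k=2&72&272&1056&4160&16512&65792
\end{array}
\]
The last row stays just above the first, as Remark~\ref{re:two} requires. The classes that are missing rationally are thus made up for by $2$-torsion in the integral homology.

Two questions remain. Proposition~\ref{pr:optimal} says nothing about pairs with cells in many dimensions. \emph{Is there a finite free $(\BZ/p)^r$-pair with $r\le7$ whose homology modulo $p$ is nonzero and of total rank less than $2^r$?}

For $k=\BQ$ the pair $(W_{11},A_{11})$ and its powers lower the base $1.968$ to $1.9605$, which is the constant found in \cite{IW} for complexes of modules. \emph{For a fixed odd prime $p$, is the least exponential growth rate the same for finite free pairs as for finite free complexes over the group algebra?}

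\end{document}
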